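# The sixteen-vertex model on random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the general two-state vertex model on 4-valent planar maps, which is the planar limit of the two-matrix model with an arbitrary even quartic potential. An identity valid in every genus turns the model into an eigenvalue integral, whose planar limit we express with genus two theta functions. The generating function is differentially algebraic. For positive weights outside an explicit hypersurface, we prove that its coefficients behave as $Ct_c^{-n}n^{-2-1/m}$ for an integer $m\ge2$, with $m=2$ almost everywhere.

## 1. Introduction

We compute the generating function of the most general two-state vertex model on 4-valent planar maps. Every half-edge carries a state, 1 or 2. A vertex whose half-edges carry $i,j,k,l$ in cyclic order has weight $w_{ijkl}=w_{jkli}$, and an edge whose halves carry $i,j$ has weight $P_{ij}=P_{ji}$. Let $Z(M)$ be the sum, over all assignments of states, of the product of these weights, and let
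$$\mathsf Q(t)=\sum_{n\ge1}Q_nt^n=\frac12\sum_MZ(M)\,t^{\mathrm v(M)},$$
where $M$ runs over rooted 4-valent planar maps and $\mathrm v$ counts vertices. This is the sixteen-vertex model on a random lattice. It is also the planar limit of the formal two-matrix integral with action
$$\tfrac12\sum(P^{-1})_{ij}\operatorname{tr}M_iM_j-\tfrac t4\sum w_{ijkl}\operatorname{tr}M_iM_jM_kM_l .$$

The weights enter the solution through a linear operator $J$ on $2\times2$ matrices. With $X^\vee=(\operatorname{tr}X)I-X$, it is given by
$$J(X)=P\,W(X^\vee P),\qquad W(Y)_{kl}=\sum_{i,j}w_{ijkl}Y_{ji}.$$
Its eigenvalues $J_1,\dots,J_4$ sum to zero. We write $e_2,e_3,e_4$ for their elementary symmetric functions. When the eigenvalues are distinct, we decompose $I=X_1+\dots+X_4$ along the eigenspaces and set $\ell_\mu=\frac12\operatorname{tr}X_\mu$.

For each $\mu$, define $h_n$ and $k_n$ by requiring that $u_n=h_n+\varepsilon k_n$ satisfy, modulo $\varepsilon^2$,
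$$u_{n+2}u_{n-2}=\tfrac{e_3}{2}u_{n+1}u_{n-1}+e_4u_n^2,\qquad(u_{-2},u_{-1},u_0,u_1)=(-J_\mu+\varepsilon,\,-1,\,1,\,J_\mu+\varepsilon),\tag{1}$$
and put
$$b_\mu(q)=\frac{\sum_{n\ge1}k_n\,q^{n(n+1)/2}}{\sum_{n\ge0}(2n+1)h_n\,q^{n(n+1)/2}}.$$
We will see that $b_\mu$ is, up to an affine change, a quotient of derivatives of a genus two theta function. Throughout, $D=q\,d/dq$.

**Theorem 1.1.** *For generic weights, let $\beta=\sum_\mu\ell_\mu b_\mu$ and $T=D\beta=q+O(q^2)$, and let $q(t)$ be the compositional inverse of $T$. Then*
$$\frac{d}{dt}\big(t^2+t^2\mathsf Q(t)\big)=2\beta(q(t)).\tag{2}$$
*Equivalently,*
$$Q_n=\frac{2}{(n+1)(n+2)}\,[q^0]\,T(q)^{-n}.$$

Each $Q_n$ is a polynomial in the $e_j$ and the numbers $\sigma_j=\frac12\operatorname{tr}(J^jI)=\sum_\mu\ell_\mu J_\mu^j$, so all other weights are covered by taking limits. The series begins
$$\mathsf Q=2\sigma_1t+(18\sigma_1^2-10\sigma_2-e_2)t^2+(216\sigma_1^3-216\sigma_1\sigma_2+42\sigma_3-12e_2\sigma_1-3e_3)t^3+\cdots.$$

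Our second theorem gives the critical behaviour. Call the weights *non-degenerate* if the $J_\mu$ are distinct and $e_3e_4\ne0$.

**Theorem 1.2.** *Suppose that the weights are non-negative and non-degenerate, with $w_{ijji}>0$ for all $i,j$. Then $T'$ has a first positive zero $q_c$, and $T$ is analytic on $[0,q_c]$. If this zero has order $m-1$, then*
$$Q_n\sim C\,T(q_c)^{-n}\,n^{-2-1/m}$$
*for some $C>0$. For fixed $w$, we have $m=2$ for almost every $P$. We also have $m=2$ whenever only one $\ell_\mu$ is non-zero.*

These are the exponents that the KPZ relation [14] assigns to the central charges $1-6/(m(m+1))$. In particular, the logarithmic behaviour associated with central charge 1 is confined to degenerate weights. We do not classify the asymptotics for degenerate weights, and we do not bound $m$. Section 7.3 gives non-degenerate weights with $m\ge3$.

Several families of weights have been solved separately. Boulatov and Kazakov treated the Ising model in a field [1]. The $ABAB$ model and its asymmetric version were solved in [13, 24]. The six-vertex model was studied by Zinn-Justin [23] and Kostov [15], and solved rigorously by Elvey Price and Zinn-Justin [4]; see also [2, 3]. All these families are degenerate. Kazakov and Zinn-Justin [13] asked for a solution of the eight-vertex model, and other members of the class have been studied numerically for want of an exact solution [12, 18]. The eight-vertex model is a case in which $\beta$ has a single term. The general model has no known solution on the square lattice.

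The main new step is Theorem 2.1, which reduces the model to eigenvalues. Several other ideas are borrowed. The auxiliary Gaussian matrix extends that of [15, 23]. The variational argument of Section 3 is modelled on the Mhaskar–Saff functional [19]. Genus two curves made from a torus with two glued slits appear in the physics of elliptic matrix models [9, 10]. The link between recurrences such as (1) and elliptic functions is described in [11], and the surgeries of Section 6 are standard for translation surfaces [16].

The article is organised as follows. Section 2 derives the eigenvalue integral, and Section 3 reduces its planar limit to a linear problem. In Section 4 we solve that problem and prove Theorem 1.1. Section 5 uses modular properties of the solution to factorise $T'$ and to show that $\mathsf Q$ is differentially algebraic. Section 6 proves Theorem 1.2, and Section 7 treats particular cases.

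## 2. An eigenvalue integral for $\mathsf Q(t)$

Let $\Phi=(\Phi_{ij})$ be a $2\times2$ block matrix with $N\times N$ blocks of indeterminates. Define a formal Gaussian expectation, with values in $\mathbb C[[\hbar]]$, by Wick's rule and
$$\langle(\Phi_{ij})_{mn}(\Phi_{kl})_{n'm'}\rangle=\hbar\,w_{ijkl}\,\delta_{mm'}\delta_{nn'}.$$
In this section we only assume that $w_{ijkl}=w_{klij}$, which leaves ten vertex weights. Put
$$\mathcal Z_{N,N'}=\big\langle\det(1-P\Phi)^{-N'}\big\rangle=\Big\langle\exp\Big(N'\sum_{k\ge1}\tfrac1k\operatorname{tr}(P\Phi)^k\Big)\Big\rangle .$$

By Wick's rule, $\log\mathcal Z_{N,N'}$ is a sum over maps of all genera. A map has weight $1/|\mathrm{Aut}|$, times $N'$ per vertex, $N$ per face, $\hbar w$ per edge and $P$ per corner. Its edges and corners are the vertices and edges of its medial map. The medial construction is a bijection from rooted planar maps with $n$ edges to rooted 4-valent planar maps with $n$ vertices, and a map with $n$ edges has $2n/|\mathrm{Aut}|$ rootings. For rotation invariant weights, Euler's formula therefore gives
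$$\mathsf Q(t)=\lim_{N\to\infty}N^{-2}\,t\partial_t\log\mathcal Z_{N,N}\big|_{\hbar=t/N}.\tag{3}$$

Let $\psi$ denote $P\Phi$ in the case $N=\hbar=1$. The symmetric form $(X,Y)=\operatorname{tr}X^\vee Y$ satisfies $(X,X)=2\det X$, and $J(X)=\langle(X,\psi)\psi\rangle$. Hence $J$ is self-adjoint for this form. Its trace is $e_1=2\det P\,(w_{1122}-w_{1221})$, which vanishes for rotation invariant weights. Define
$$V(s)=\tfrac s2\big(I,(1+sJ)^{-1}I\big)=\sum_\mu\frac{\ell_\mu s}{1+J_\mu s},$$
$$E(s,s')=1+\tfrac{e_1}2(s+s')+e_2ss'+\tfrac{e_3}2ss'(s+s')+e_4s^2s'^2 .$$

**Theorem 2.1.** *Let $s_1,\dots,s_N$ be the eigenvalues of $S=\Gamma\Gamma^*$, where $\Gamma$ is an $N\times N'$ matrix of independent standard complex Gaussians. As series in $\hbar$,*
$$\mathcal Z_{N,N'}=\mathbb E\Big[\prod_me^{s_m-V(\hbar s_m)/\hbar}\prod_{m,n}E(\hbar s_m,\hbar s_n)^{-1/2}\Big].\tag{4}$$

*Proof.* Write $\Psi=P\Phi$, and let $\Sigma$ be the covariance of $\psi$. We prove more generally that, for any symmetric $\Sigma$ and any $L\in SL_2$, the right side of (4) equals $\langle\det(L-\Psi)^{-N'}\rangle$ when $V(s)=\frac s2(L,(1+sJ)^{-1}L)$.

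The coefficients of both sides are polynomials in $\Sigma$ and $L$. They are unchanged by $(L,\psi)\mapsto(gLg',g\psi g')$ for $g,g'\in SL_2$. We may thus assume that $J$ has distinct eigenvalues, choose $g,g'$, and then assume $L_{11}\ne0$.

*Choice of bases.* Let $C(u,v;u',v')=\langle(u^{\mathsf T}\psi v)(u'^{\mathsf T}\psi v')\rangle$. The determinant of the bilinear form $C(u,\cdot\,;u,\cdot)$ is a binary quartic in $u$. Hence there are $u,v\ne0$ with $C(u,v;u,\cdot)=0$. Complete $u$ to a basis $(u,u')$.

If $C(u,v;u',v)$ vanished, then in bases starting with $u$ and $v$, the entry $\psi_{11}$ would be correlated with $\psi_{22}$ only. The matrix $\operatorname{diag}(0,1)$ would then be an isotropic eigenvector of $J$. This is impossible for a self-adjoint operator with distinct eigenvalues. So we can choose $v'$ independent of $v$ with $C(u,v;u',v')=0$. In these bases, rescaled to have determinant 1,
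$$\Psi=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\Sigma_{aa}=\Sigma_{ab}=\Sigma_{ad}=0,\qquad\Sigma_{ac}\ne0.\tag{5}$$

*A change of variables.* Write $L-\Psi=\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)$. Let $h=\log(\mathsf A/L_{11})$, a power series in $a$, and let $\mathcal X=\sum_{m,n}[h,c]_{mn}\,\partial/\partial c_{mn}$. By (5), Gaussian integration by parts reads
$$\langle a_{nm}f\rangle=\hbar\Sigma_{ac}\langle\partial f/\partial c_{mn}\rangle .$$
Apply it to $[h,c]_{mn}f$ and sum over $m,n$. The left side vanishes because $\operatorname{tr}(a[h,c])=0$. The divergence of $\mathcal X$ is $\sum(h_{mm}-h_{nn})=0$. Hence $\langle\mathcal Xf\rangle=0$ for every series $f$, and so $\langle e^{\mathcal X}f\rangle=\langle f\rangle$.

The operator $e^{\mathcal X}$ replaces $\mathsf C$ by $\mathsf{ACA}^{-1}$, and Schur's formula gives $\det(L-\Psi)=\det(\mathsf{AD}-\mathsf{ACA}^{-1}\mathsf B)$. Therefore
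$$\langle\det(L-\Psi)^{-N'}\rangle=\langle\det(\mathsf{AD}-\mathsf{CB})^{-N'}\rangle=\mathbb E\big\langle e^{-\operatorname{tr}S(\mathsf{AD}-\mathsf{CB}-1)}\big\rangle .$$

*Gaussian integration.* The covariance is invariant under simultaneous conjugation of the blocks, so we may take $S$ diagonal. The exponent then splits into independent parts. The entries with indices $(m,m)$ contribute
$$\det(1+\hbar s_mJ)^{-1/2}\,e^{s_m-V(\hbar s_m)/\hbar}.$$
For $m<n$, the entries with indices $(m,n)$ and $(n,m)$ contribute $\tilde E(\hbar s_m,\hbar s_n)^{-1}$, where
$$\tilde E(s,s')=\det\big(1+(sR+s'R^{\mathsf T})\Sigma\big),\qquad x^{\mathsf T}Ry=x_ay_d-x_cy_b .$$

The polynomial $\tilde E$ is symmetric. It has degree at most 2 in each variable, since $R$ has rank 2, and $\tilde E(s,s)=\det(1+sJ)$. The coefficient of $s^2$ in $\tilde E(s,0)$ is $\Sigma_{ab}\Sigma_{cd}-\Sigma_{ad}\Sigma_{bc}=0$. These properties force $\tilde E=E$. ∎

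## 3. The planar limit

Let $V(s)=s+O(s^2)$ and $E(s,s')=E(s',s)$, with $E(0,0)=1$, now be arbitrary power series. Define $\mathsf Q$ by (3) and (4).

**Lemma 3.1.** *There is a unique linear functional $\mathcal L:\mathbb C[\xi]\to\mathbb C[[t]]$ whose moments $\mathcal L_k=\mathcal L[\xi^k]$ satisfy $\mathcal L_0=1$ and, for $k\ge0$,*
$$\sum_{i+j=k}\mathcal L_i\mathcal L_j=\mathcal L\big[\xi^{k+1}V'(t\xi)\big]+t\,(\mathcal L\otimes\mathcal L)\big[\xi^{k+1}(\partial_1\log E)(t\xi,t\xi')\big].\tag{6}$$
*Moreover, $1+\mathsf Q=t^{-1}\mathcal L[V(t\xi)]$. In particular, $Q_n$ is a polynomial in the coefficients of $V$ and $E$.*

*Proof.* The right side of (6) is $\mathcal L_{k+1}+O(t)$. So (6) determines each $\mathcal L_k$ modulo $t^n$, by induction on $n$ and then on $k$.

The variables $\xi_m=s_m/N$ have density proportional to $\prod_{m<n}(\xi_m-\xi_n)^2e^{-N\sum\xi_m}$. Put $x_k=N^{-1}\sum\xi_m^k$. By Wick's rule and Euler's formula, a joint cumulant of $l$ polynomials in the $x_k$ is $N^{2-2l}$ times a polynomial in $1/N$. The integrand of (4) has the form $e^{N^2H}$ with $H\in t\,\mathbb C[x_1,x_2,\dots][[t]]$. After reweighting by it, the means of the $x_k$ therefore converge coefficientwise, and their covariances are $O(N^{-2})$.

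Integrating $\sum_m\partial_{\xi_m}(\xi_m^{k+1}\,\cdot\,)$ by parts shows that the limiting means satisfy (6). Differentiating (4) in $t$, and using (6) with $k=0$, gives the formula for $\mathsf Q$. ∎

Suppose now that $V$ and $E$ are real and convergent, and let
$$K(s,s')=\log\frac{(s-s')^2}{E(s,s')}.$$

**Proposition 3.2.** *Assume that for small $q>0$ there are probability measures $\nu_q$, with support $[0,r(q)]$, such that*
$$\int K(s,s')\,d\nu_q(s')=2\log q\qquad(0\le s\le r(q)).\tag{7}$$
*Assume also that $r(q)\sim4q$ is continuous and increasing, and that $\beta(q)=\frac12\int V\,d\nu_q$ is a convergent series $q+O(q^2)$. Then (2) holds with $T=D\beta$.*

*Proof.* Fix $q_1$ so small that $T$ increases on $[0,q_1]$ and that, on $[0,r(q_1)]$, we have $V'>0$, $(sV')'>0$, and $\partial_1K(s,s')>0$ for $s>s'$. The last condition shows that the left side of (7) is at least $2\log q$ on all of $[0,r(q_1)]$.

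For small $t>0$, let $\rho$ maximise
$$\tfrac12\iint K\,d\rho\,d\rho-\int V\,d\rho$$
among positive measures of mass $t$ on $[0,r(q_1)]$. A maximiser exists by upper semicontinuity. It is the logarithmic equilibrium measure in the smooth external field $\tilde V=V+\int\log E(\cdot,s')\,d\rho(s')$. By Frostman's conditions [19, Ch. I], the function $U=\int K(\cdot,s')\,d\rho(s')-V$ is continuous, equals a constant $u(t)$ on the support of $\rho$, and is at most $u(t)$ elsewhere.

For small $t$ we have $\tilde V'>0$ and $(s\tilde V')'>0$. Thus $U$ would be decreasing to the left of the support, and strictly concave in $\log s$ on any gap. Either would force $U>u(t)$ somewhere. So the support is an interval $[0,r]$.

Integrating $U\le u(t)$ against $\nu_q$ gives
$$2t\log q-2\beta(q)\le u(t)\qquad(0<q\le q_1),$$
with equality when $r(q)=r$. This value of $q$ maximises $t\log q-\beta(q)$, so it is $q(t)$. Consequently $r\sim4t$, and
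$$u(t)=2t\log q(t)-2\beta(q(t)),\qquad u'(t)=2\log q(t).$$

Let $\mathcal F(t)$ be the maximal value of the functional. Testing with $(t'/t)\rho$ gives $\mathcal F(t')\ge\mathcal F(t)+u(t)(t'-t)+O((t'-t)^2)$. Exchanging $t$ and $t'$ shows that $\mathcal F'=u$. Since $\int V\,d\rho=tu-2\mathcal F$, we obtain
$$\frac d{dt}\int V\,d\rho=tu'-u=2\beta(q(t)).$$

Finally, $\rho$ is stationary under $s\mapsto s+\varepsilon s^{k+1}$. This says that the law of $\xi=s/t$ under $\rho/t$ satisfies (6). That law is supported in $[0,5]$, so by the induction in Lemma 3.1 its moments have the $\mathcal L_k$ as asymptotic expansions. Hence $\int V\,d\rho$ has the asymptotic expansion $t^2(1+\mathsf Q)$, and (2) follows. ∎

## 4. Solution in terms of theta functions

From now on $e_1=0$. Let $\theta_1,\dots,\theta_4$ be Jacobi's theta functions and $\wp$ the Weierstrass function, for the lattice $\pi(\mathbb Z+\tau\mathbb Z)$. Put
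$$(\omega_1,\dots,\omega_4)=\big(0,\tfrac\pi2,\tfrac{\pi(1+\tau)}2,\tfrac{\pi\tau}2\big).$$
Then $\theta_1(z+\omega_\mu)$ is a constant multiple of $e^{c_\mu z}\theta_\mu(z)$, with $c_\mu\in\{0,-i\}$. Put $\chi_1=1$ and $\chi_2=\chi_3=\chi_4=-1$.

### 4.1. Elliptic parametrisation

**Lemma 4.1.** *If the $J_\mu$ are distinct and $e_3\ne0$, then after reordering them there are $\kappa,\tau,\eta$ with*
$$J_\mu=\kappa\big(\wp(\eta_\mu)-\wp(\Lambda)\big),\qquad\eta_\mu=\eta+\omega_\mu,\quad\Lambda=2\eta .$$
*Suppose moreover that the $e_j$ and one of the $J_\mu$ are real. Then we can take $\kappa$ real with the sign of $e_3$, and $0<\Lambda<\pi/2$. We can take $\operatorname{Re}\tau=0$ if all the $J_\mu$ are real, and $\operatorname{Re}\tau=\frac12$ otherwise.*

*Proof.* Let $\rho_i=\frac12(J_1+J_{i+1})$ for $i=1,2,3$. Then $e_3=8\rho_1\rho_2\rho_3$, the $\rho_i^2$ are distinct, and the $J_\mu$ are the sums $\pm\rho_1\pm\rho_2\pm\rho_3$ with an even number of minus signs. Choose a lattice and a point $\Lambda$ so that the differences between $\wp(\Lambda)$ and the three half-period values of $\wp$ are $r_i^2=\rho_1\rho_2\rho_3/\rho_i^2$. The half-argument formula [22, Ch. XX],
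$$\wp(\Lambda/2)=\wp(\Lambda)+r_1r_2+r_2r_3+r_3r_1,$$
gives the first claim after rescaling the lattice.

In the real case, take $J_1$ real and suppose $e_3>0$. The $r_i^2$ are then all positive, or one is positive and two are complex conjugates. So the lattice is rectangular or rhombic, and $\Lambda$ can be taken between 0 and the real half-period. If $e_3<0$, apply this to $-J$. ∎

Let $\lambda=\theta_1'(0)^2/\theta_1(\Lambda)^2$ and $\hat q=\kappa\lambda q$, and define
$$B_\mu(\hat q)=\frac{\sum_{n\ge0}\chi_\mu^n\,\hat q^{\,n(n+1)/2}\,\theta_\mu'((2n+1)\eta)}{\sum_{n\ge0}(2n+1)\chi_\mu^n\,\hat q^{\,n(n+1)/2}\,\theta_\mu((2n+1)\eta)}.$$
By homogeneity we may take $\kappa=1$ in the proofs of this section. Put
$$x(z)=\wp(\Lambda)-\wp(z)=\lambda\,\frac{\theta_1(z+\Lambda)\theta_1(z-\Lambda)}{\theta_1(z)^2}.$$
For $x=x(z)$ and $x'=x(z')$, we claim that
$$x^2x'^2E(1/x,1/x')=x^2\big(x'-x(z+\Lambda)\big)\big(x'-x(z-\Lambda)\big)=(x-x')^2\,x(z+z')\,x(z-z').\tag{8}$$
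The second equality follows by writing each difference of values of $\wp$ as a theta quotient. It shows that the middle expression is symmetric, so it has the form $x^2x'^2+A_2xx'+A_3(x+x')+A_4$. On the diagonal it vanishes at $z=\eta_\mu$, where $x=-J_\mu$. This determines $A_2,A_3,A_4$ and proves the first equality.

**Lemma 4.2.** *We have*
$$b_\mu(q)=\frac{B_\mu(\hat q)-B_\mu(0)}{\kappa\,\wp'(\eta_\mu)}.$$

When a division by zero occurs in (1), this formula gives the limiting value of $b_\mu$.

*Proof.* Let
$$a_n(z)=\chi_\mu^n\lambda^{n(n+1)/2}\,e^{-(2n+1)B_\mu(0)z}\,\theta_\mu(z+(2n+1)\eta)/\theta_\mu(\eta).$$
Then $a_{n+1}a_{n-1}/a_n^2=x(z+\eta_\mu+n\Lambda)$. Setting $x'=0$ in the first equality of (8) gives $x(z)^2x(z+\Lambda)x(z-\Lambda)=\frac{e_3}2x(z)+e_4$. So $a_n(z)$ satisfies the recurrence in (1).

We also have $a_0=1+O(z^2)$ and $a_{-n-1}(z)=-a_n(-z)$. The ratio above, at $n=0$, then gives $a_1=J_\mu+\wp'(\eta_\mu)z+O(z^2)$. Hence $h_n=a_n(0)$ and $k_n=a_n'(0)/\wp'(\eta_\mu)$, which is the claim. ∎

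### 4.2. The measure $\nu_q$

Assume that $\tau$ is imaginary and $0<\Lambda<\pi/2$, and let $q>0$ be small. Define
$$F(z,\zeta)=\sum_{n\in\mathbb Z}\hat q^{\,n^2/2}\zeta^n\,\theta_1(z+n\Lambda).$$
This function is odd under $(z,\zeta)\mapsto(-z,1/\zeta)$, changes sign under $z\mapsto z+\pi$, and satisfies
$$F(z+\pi\tau,\zeta)=-e^{-i\pi\tau-2iz}F(z,e^{-2i\Lambda}\zeta),\qquad F(z+\Lambda,\hat q\zeta)=\hat q^{-1/2}\zeta^{-1}F(z,\zeta).\tag{9}$$
Near $z=0$, and for $|\zeta|=1$,
$$F(z,\zeta)=\theta_1'(0)\big(z+\sqrt q\,(\zeta-\zeta^{-1})\big)+O(|z|^2+q).\tag{10}$$

For $|\zeta|=1$, Rouché's theorem gives a unique zero $z(\zeta)$ in the period rectangle centred at 0. We have $\overline{z(\zeta)}=z(1/\zeta)=-z(\zeta)$, so it is purely imaginary. Let $\tilde\nu$ be the law of $z(\zeta)$ for uniform $\zeta$. It is a symmetric measure on a vertical segment $\mathcal I$. Let $\nu_q$ be its image under $s=1/x(z)$.

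The function $z(e^{i\phi})/\sqrt q$ is analytic in $(\sqrt q,\phi)$ and equals $-2i\sin\phi$ at $q=0$. So $\nu_q$ has support $[0,r(q)]$, where $r(q)\sim4q$ is analytic in $\sqrt q$ and hence increasing for small $q$.

**Proposition 4.3.** *The measure $\nu_q$ satisfies (7), and*
$$\frac12\int\frac{s}{1+J_\mu s}\,d\nu_q(s)=b_\mu(q).$$

*Proof.* Let $\mathcal R_c(z)$ be the mean of $\log|F(z,\zeta)|$ over $|\zeta|=c$, and let
$$Y(z)=\int\log|\theta_1(z-z')|\,d\tilde\nu(z').$$
The difference $\mathcal R_1-Y$ is harmonic near the period rectangle. By (9) and the symmetry of $\tilde\nu$, it is doubly periodic. It is therefore constant. By (9) again,
$$\mathcal R_1(z\pm\Lambda)=\tfrac12\log\hat q+\mathcal R_{\hat q^{\mp1}}(z).\tag{11}$$
We will use Jensen's formula: the derivative of $\mathcal R_c(z)$ in $\log c$ is the winding number of $F(z,\cdot)$ on $|\zeta|=c$.

Let $z$ be interior to $\mathcal I$. The term $n=\pm1$ dominates $F$ on the circle $|\zeta|=\hat q^{\mp1}$, so there are two zeros between these circles. Both lie on $|\zeta|=1$, since $z(\zeta)$ takes the value $z$ at least twice. Hence $\mathcal R_{\hat q^{\mp1}}(z)-\mathcal R_1(z)=-\log\hat q$, and (11) gives
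$$Y(z+\Lambda)+Y(z-\Lambda)-2Y(z)=-\log\hat q .$$
This extends to the endpoints by continuity. It says that $\int\log x(z-z')\,d\tilde\nu(z')=-\log q$ on $\mathcal I$. By (8), $K=-\log x(z+z')-\log x(z-z')$, so (7) follows.

Now let $z$ be near $\eta_\mu$. The term $n=0$ dominates on $|\zeta|=1$, and the term $n=-1$ dominates on $|\zeta|=\hat q$. So there is a single zero $\zeta(z)$ between these circles, and
$$Y(z)-Y(z-\Lambda)=\tfrac12\log\hat q-\log|\zeta(z)|.$$
Let $\Upsilon(z)=\int(\theta_1'/\theta_1)(z-z')\,d\tilde\nu(z')$. Differentiating gives
$$\Upsilon(z)-\Upsilon(z-\Lambda)=\frac{\partial_zF}{\zeta\,\partial_\zeta F}(z,\zeta(z)).$$

Pairing the terms $n$ and $-n-1$ shows that $\zeta(\eta_\mu)=\chi_\mu\hat q^{1/2}e^{-c_\mu\Lambda}$, and that the right side equals $2B_\mu(\hat q)$ at $z=\eta_\mu$. The function $\Upsilon$ is odd and quasi-periodic, and $\eta_\mu-\Lambda=2\omega_\mu-\eta_\mu$. Thus $\Upsilon(\eta_\mu)-B_\mu(\hat q)$ does not depend on $q$.

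Finally, for $s=1/x(z)$,
$$\frac s{1+J_\mu s}=\frac1{\wp(\eta_\mu)-\wp(z)}=\frac1{\wp'(\eta_\mu)}\Big(\frac{\theta_1'}{\theta_1}(\eta_\mu+z)+\frac{\theta_1'}{\theta_1}(\eta_\mu-z)-2\frac{\theta_1'}{\theta_1}(\eta_\mu)\Big).$$
The integral against $\tilde\nu$ tends to 0 with $q$. It therefore equals $2(B_\mu(\hat q)-B_\mu(0))/\wp'(\eta_\mu)$, and Lemma 4.2 concludes. ∎

*Proof of Theorem 1.1.* Lemma 4.1 and Propositions 3.2 and 4.3 prove (2) when the $J_\mu$ are real and distinct with sum 0, $e_3>0$, and the $\ell_\mu$ are real with sum 1. The coefficients of both sides are rational in these parameters, so (2) holds identically. Differentiating it and using $d\beta=t\,dq/q$ gives
$$1+\sum_{n\ge1}\binom{n+2}2Q_nt^n=t\,\frac{d\log q}{dt}.\tag{12}$$
The formula for $Q_n$ follows by taking residues. ∎

## 5. Modular properties and differential equations

We keep the parametrisation of Lemma 4.1. Write $\hat q=e^{2\pi i\tau'}$ and define
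$$\Theta_\mu(z_1,z_2)=\sum_{n\in\mathbb Z}\chi_\mu^n\,\hat q^{\,(2n+1)^2/8}e^{(2n+1)iz_2}\,\theta_\mu(z_1+(2n+1)\eta),\qquad\Theta_{5,6}=F(z_1,\pm e^{2iz_2}).$$
Up to constant factors, these are the six odd Riemann theta functions with period matrix
$$\Omega=\begin{pmatrix}\tau&\Lambda/\pi\\ \Lambda/\pi&\tau'\end{pmatrix}.$$
They satisfy $D\Theta_k=-\frac18\partial_2^2\Theta_k$, and $B_\mu=i\,\partial_1\Theta_\mu(0)/\partial_2\Theta_\mu(0)$. Let $\mathsf H_k$ be $\partial_2\Theta_k(0)$ divided by its leading term in $q$. Then $\mathsf H_1,\dots,\mathsf H_4$ are the denominators of $b_1,\dots,b_4$, and $\mathsf H_5\mathsf H_6$ is a series in $q$.

We use the following classical facts [5, 7]. For any $\Omega$, the six gradients $d\Theta_k(0)$ are non-zero, and there are two possibilities.

- The polarised abelian surface is a product of two elliptic curves. Each gradient is then a multiple of one of the two coordinate forms.
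- The divisor $\Theta_k=0$ is a smooth genus two curve, with hyperelliptic involution $z\mapsto-z$. Its Weierstrass points are the half-periods that translate $\Theta_k$ into the six odd functions, up to exponential factors. The gradients are pairwise independent, and they give the holomorphic forms with a double zero at these points.

**Proposition 5.1.** *We have*
$$DT=q\,\mathsf H_1\cdots\mathsf H_6\sum_{\mu=1}^4\frac{\ell_\mu}{\mathsf H_\mu^4}.\tag{13}$$

*Proof.* Let $\Omega$ be an arbitrary period matrix and let $\Theta=\Theta_k$. For $u,v\in\mathbb C^2$ put $f_j=\partial_v^j\Theta(0)$ and $g_j=\partial_u\partial_v^j\Theta(0)$. The expression
$$\mathcal W(u,v)=g_4f_1^2-2g_2f_3f_1-g_0f_5f_1+2g_0f_3^2$$
is linear in $u$ and vanishes at $u=v$. So it equals $\det(u,v)\,\mathcal W_0(v)$ for a binary quintic $\mathcal W_0$. We claim that
$$\mathcal W_0(v)=C\prod_{l\ne k}\partial_v\Theta_l(0)\tag{14}$$
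for a constant $C$. By the heat equation, $D^2(g_0/f_1)=\mathcal W/(64f_1^3)$ when $u,v$ are the coordinate vectors. Thus (14) gives $D^2b_\mu=q\,\mathsf H_1\cdots\mathsf H_6/\mathsf H_\mu^4$, the constant being fixed by $b_\mu=q+O(q^2)$. This is (13).

To prove (14), suppose that the curve $\mathcal C=\{\Theta=0\}$ is smooth and that $\partial_v\Theta_l(0)=0$ for some $l\ne k$. On $\mathcal C$ consider
$$\Xi=\frac{\Theta_{vvvv}\Theta_v^2-2\Theta_{vvv}\Theta_{vv}\Theta_v+\Theta_{vv}^3}{\Theta_v^3}.$$
A direct computation shows that $\Xi$ is unchanged when $\Theta$ is multiplied by the exponential of an affine function. So it is an odd meromorphic function on $\mathcal C$.

The divisor of $\Theta_v$ on $\mathcal C$ is canonical, so it is twice the Weierstrass point associated with $\Theta_l$. Near that point we may replace $\Theta$ by the odd function $\Theta_l$, whose even derivatives vanish there. Hence $\Xi$ has a single pole, of order at most 3. The orders 1 and 3 are Weierstrass gaps, so oddness forces $\Xi=0$. Differentiating $\Xi$ at the origin along the tangent $u$ to $\mathcal C$, for which $g_0=0$, gives $\mathcal W(u,v)=0$. Here $f_1\ne0$, so $\det(u,v)\ne0$ and $\mathcal W_0(v)=0$.

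This proves (14) with $C$ a function of $\Omega$. It is holomorphic on the whole Siegel half-space, because no gradient vanishes.

Multiplying $\Theta$ by the exponential of a quadratic form acts infinitesimally by
$$\delta f_3=6Af_1,\qquad\delta f_5=20Af_3,\qquad\delta g_2=2Ag_0+2A'f_1,\qquad\delta g_4=12Ag_2+4A'f_3$$
for some $A,A'$. These variations leave $\mathcal W$ unchanged. By the theta transformation formula, the two quintics in (14) therefore transform in the same way under the level two subgroup of $Sp_4(\mathbb Z)$, up to eighth roots of unity. Both acquire the power $5/2$ of the determinant. So $C^8$ is a holomorphic modular form of weight 0, and it is constant by Koecher's principle [8]. ∎

The constant in (14) is non-zero for $k\le4$, since $D^2b_\mu\ne0$. It is then non-zero for all $k$, since $Sp_4(\mathbb Z)$ permutes the odd functions transitively.

**Lemma 5.2.** *If $0<\Lambda<\pi$, then $\mathsf H_1\cdots\mathsf H_6$ has only simple zeros in $|\hat q|<1$.*

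*Proof.* If two factors vanished together, the surface would be a product and $dz_1/\pi$ would be pulled back from one of the two elliptic curves. By Riemann's bilinear relation, its periods would then form a lattice of covolume $\operatorname{Im}\tau$. This is impossible, as they include $1$, $\tau$ and $\Lambda/\pi$.

If only $\mathsf H_k$ vanishes, then (14) at $f_1=0$ gives $2g_0f_3^2\ne0$. Hence $Df_1=-f_3/8\ne0$. ∎

**Proposition 5.3.** *There is a single non-trivial algebraic differential equation in $t$ satisfied by $\mathsf Q(t)$ for all weights.*

*Proof.* For generic $\Omega$, each odd theta function has the form $Ce^{\mathcal A(z)}\sigma(\mathcal Bz)$. Here $\mathcal A$ is a quadratic form, $\mathcal B$ is a $2\times2$ matrix, and $\sigma$ is the sigma function of a genus two curve. The Taylor coefficients of $\sigma$ are fixed polynomials in the four coefficients of the curve [17].

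By the heat equation, all the $D^jB_\mu$ are thus fixed rational functions of 12 quantities. It follows that $t$ and all the $d^j\beta/dt^j$ are fixed rational functions of finitely many quantities. Some fixed non-zero polynomial in them therefore vanishes. By (2), this is a differential equation for $\mathsf Q$. It holds for generic weights, and hence for all weights by continuity. ∎

## 6. Proof of Theorem 1.2

The matrix $P\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ is an eigenvector of $J$, with the real eigenvalue $\det P\,(w_{1212}-w_{1122})$. So the real case of Lemma 4.1 applies. Then $\hat q/q$ is real, and $T$ is meromorphic in $|\hat q|<1$. Since $e_4\ne0$, we have $\Lambda\ne\pi/3$.

**Lemma 6.1.** *Each of the intervals $-1<\hat q<0$ and $0<\hat q<1$ contains a zero of $\mathsf H_1\cdots\mathsf H_6$.*

*Proof.* Let $d$ be small and real or imaginary. Cut the torus $\mathbb C/\pi(\mathbb Z+\tau\mathbb Z)$ along $[-d,d]$ and $\Lambda+[-d,d]$. Glue each side of one slit to the opposite side of the other by translation. This gives a genus two surface on which $dz$ has two simple zeros.

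Let $\mathsf a_1,\mathsf b_1$ be the standard cycles of the torus, $\mathsf a_2$ a loop around one slit, and $\mathsf b_2$ a path joining the slits. The periods of $dz/\pi$ on $\mathsf a_1,\mathsf a_2,\mathsf b_1,\mathsf b_2$ are $1,0,\tau,\Lambda/\pi$. So the period matrix is $\Omega$, for some $\tau'$.

Complex conjugation acts on the surface. It fixes $\mathsf a_1$, reverses $\mathsf a_2$, and fixes $\mathsf b_2$ modulo $\mathsf a_2$. Hence $2\operatorname{Re}\tau'\in\mathbb Z$, and $\hat q$ is real. As $d\to0$, the cycle $\mathsf a_2$ is pinched and $\hat q$ is asymptotic to a non-zero multiple of $d^2$ [5, Ch. III]; compare (10). So horizontal and vertical slits give opposite signs of $\hat q$.

We now deform each family, keeping the symmetry and the periods of $dz$, until $dz$ has a double zero on a smooth surface. There $dz$ is proportional to one of the gradients, so some $\mathsf H_k$ vanishes. Along the way $\hat q$ stays real and non-zero, so its sign does not change.

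For horizontal slits, increase $d$ to $\Lambda/2$. The two zeros merge at $z=\eta$. The surface remains smooth, because the other gap between the slits has length $\pi-2\Lambda>0$.

For vertical slits, increase $|d|$ until each slit closes up. The surface degenerates into two tori joined at a point. The period matrix extends continuously through this separating degeneration [5, Ch. III]. Continue by joining the two tori along a growing horizontal slit centred at that point. The horizontal closed geodesics of one torus have length $\Lambda$. Those of the other have length $\pi-\Lambda$ if $\operatorname{Re}\tau=0$, and $\pi-2\Lambda$ if $\operatorname{Re}\tau=\frac12$. The two lengths differ. When the slit reaches the shorter one, the two zeros merge on a smooth surface. ∎

*The singularity on the positive axis.* Inserting a vertex with a loop into an edge always gives positive weight, because $w_{ijji}>0$. So $\mathsf Q$ has a finite radius of convergence $t_c$, which is clearly positive. By (12),
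$$\log\frac{q(t)}t=\sum_{n\ge1}\frac{(n+1)(n+2)}{2n}\,Q_nt^n .\tag{15}$$
Thus $q(t)$ increases on $[0,t_c)$ to a limit $q_c$. At the points of $[0,q_c)$ where $|\hat q|<1$, the identity $T(q(t))=t$ shows that $T$ is finite and $T'>0$.

Let $q_1>0$ be a zero given by Lemma 6.1. By (13) and Lemma 5.2, either $T$ has a pole at $q_1$ or $T'(q_1)=0$. Hence $q_c\le q_1$, and $T$ is meromorphic at $q_c$. Since $T(q)\to t_c$, it is analytic there. Pringsheim's theorem forces $T'(q_c)=0$. Therefore
$$q(t)=q_c-C_1(1-t/t_c)^{1/m}+\cdots,\qquad C_1>0,$$
with a convergent Puiseux expansion. By (2), $\mathsf Q(t_c)$ is finite.

*The rest of the circle.* Let $G(t)=P+O(t)$ be the symmetric matrix counting planar diagrams with two legs, indexed by the states at their ends. Then $\mathsf Q=\frac12\operatorname{tr}(P^{-1}G)-1$.

Decomposing along 2-edge cuts, which is the medial form of Tutte's decomposition into non-separable maps [21], gives an equation $G=\mathcal G(t,G)$. Apart from its constant term $P$, the series $\mathcal G$ is a non-negative combination of monomials of degree $n$ in $t$ and $2n$ in $G$, for $n\ge1$. The one-vertex terms give $2\mathsf Q\ge t\,w_{ijji}G_{ij}^2$ coefficientwise, so $G(t_c)$ is finite.

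Discard any entry of $G$ that vanishes identically. By inserting loops, each remaining entry has two consecutive positive coefficients. For $0<t<t_c$, differentiation gives $(\partial_G\mathcal G)G'\le G'$. So the non-negative matrix $\partial_G\mathcal G(t,G(t))$ has spectral radius at most 1.

Let $|t_0|=t_c$ with $t_0\ne t_c$. Then $|G(t_0)|<G(t_c)$ entrywise. Choose $\vartheta<1$ and $t<t_c$ with $t_c\le t/\vartheta$ and $|G(t_0)|\le\vartheta^2G(t)$. Comparing monomials shows that $\mathcal G$ is analytic at $(t_0,G(t_0))$, and that its Jacobian there has spectral radius at most $\vartheta$. By the implicit function theorem, $G$ and $\mathsf Q$ are analytic at $t_0$.

The transfer theorem [6, Ch. VI] now applies to (15). Its coefficients are asymptotic to a positive multiple of $t_c^{-n}n^{-1-1/m}$, which gives the stated estimate for $Q_n$.

*The value of $m$.* If only one $\ell_\mu$ is non-zero, then (13) and Lemma 5.2 give $m=2$.

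Now fix $w$ and rescale so that $\det P=\pm1$. Since $J(PY)=\det P\cdot P\,W(Y^\vee)$, the $J_\mu$ and $\mathsf H_k$ depend only on this sign. Moreover $\ell_\mu=\det P\det Y_\mu$, where $P^{-1}=\sum Y_\mu$ is the decomposition into eigenvectors of $Y\mapsto W(Y^\vee)$. Three of these eigenvectors span the symmetric matrices, and none is isotropic.

So, away from the zeros of the three corresponding $\mathsf H_\mu$, the sum in (13) is a non-degenerate quadratic form in $P^{-1}$. At its zeros, its differential along $\det P=\pm1$ is non-zero. By Sard's theorem, for almost every $P$ all its real zeros in $q$ are simple. For almost every $P$, it also has a pole or a non-zero value at each of the countably many zeros of $\mathsf H_1\cdots\mathsf H_6$. For such $P$, Lemma 5.2 gives $m=2$. ∎

## 7. Particular cases

### 7.1. The six- and eight-vertex models

Read the states as "out" and "in", and take $P=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let $w_{1122}=1$, $w_{1212}=\gamma$ and $w_{1111}=w_{2222}=\delta$, the other weights being zero up to rotation. The eigenvalues are $1\pm\gamma$ and $-1\pm\delta$. The identity is an eigenvector for $1+\gamma$, so $\beta$ has a single term, and
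$$\mathsf Q=(2+2\gamma)t+(10+16\gamma+9\gamma^2+\delta^2)t^2+\big(66+150\gamma+132\gamma^2+54\gamma^3+(18+12\gamma)\delta^2\big)t^3+\cdots.$$
For non-degenerate $\gamma,\delta>0$, Theorem 1.2 gives the exponent $-5/2$.

The case $\delta=0$ is the limit $\tau\to i\infty$, with $\gamma=2\cos\Lambda$. Putting $\alpha=\pi/2-\eta$, and writing $\theta(z)=\theta_1(z|\tau')$, we obtain
$$T=-\frac{\cos\alpha}{8\sin^3\alpha}\,D\,\frac{\theta(\alpha)}{\theta'(\alpha)},$$
which is the parametrisation of [4].

The commutator model of [12] at $g=h=1$ corresponds to $\gamma=1$, $\delta=2$ and $t=-1$. As a numerical check, continuing our formula along the negative axis gives $1+\mathsf Q(-1)\approx0.4218$, in agreement with the bootstrap value of the second moment.

### 7.2. The Ising model in a field

Take $P=\left(\begin{smallmatrix}y&1\\1&y\end{smallmatrix}\right)$, $w_{1111}=e^\varphi$ and $w_{2222}=e^{-\varphi}$, with all other weights zero. With $A=y^2-1$, the eigenvalues are $\pm A,0,0$. Taking limits in (1) gives $b_\mu=q/(1\pm3Aq)$ for the first two and $b_\mu=q-A^2q^3$ for the others. Hence
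$$T=\frac qA\left(\frac{y^2\cosh^2(\varphi/2)}{(1+3Aq)^2}-\frac{y^2\sinh^2(\varphi/2)}{(1-3Aq)^2}-1+3A^2q^2\right).$$
This is the solution of Boulatov and Kazakov [1].

### 7.3. The Ising model with diagonal couplings

Place spins on the vertices of the dual quadrangulation. Give weight $y$ to each edge, and weight $u$ to each diagonal of a face, that joins opposite spins. In terms of domain walls,
$$P=\operatorname{diag}(1,y),\qquad w_{1111}=w_{2222}=1,\qquad w_{1122}=u,\qquad w_{1212}=u^2 .$$
The eigenvalues are $y(u\pm1)$ and $y(-u\pm u^2)$. Only the first two contribute to $\beta$, with $\ell_\pm=\pm(1\pm y)^2/(4y)$. Let $\mathsf H_\pm$ be the corresponding denominators, and let $q_1$ be the first positive zero of $\mathsf H_1\cdots\mathsf H_6$.

**Proposition 7.1.** *Let $\sqrt2-1<u<1$. The number $\varrho=\min_{[0,q_1]}(\mathsf H_-/\mathsf H_+)^2$ depends only on $u$ and lies in $(0,1)$. Put $y_c=(1-\varrho)/(1+\varrho)$. Then $m=2$ for $y_c<y\le1$, and $m\ge3$ at $y=y_c$.*

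*Proof.* The weights are non-degenerate, with real spectrum and $e_3>0$. The $\mathsf H_k$ are series in $yq$, and $\mathsf H_-/\mathsf H_+=1-6yq+O(q^2)$. So $\varrho$ depends only on $u$, and $\varrho<1$.

By (10), positive $\hat q$ corresponds to the vertical slits of Lemma 6.1. No $\mathsf H_k$ vanishes before the end of that deformation, since $dz$ has simple zeros on the smooth surfaces and Lemma 5.2 excludes a zero at the product. So the deformation ends at $q_1$, where the zeros merge at $\eta_4$.

The Weierstrass points of the slit torus are the fixed points of $z\mapsto\Lambda-z$, namely the two midpoints of the slits and the $\eta_\mu$. The midpoints differ by half the period of $\mathsf a_2$, so they correspond to $\Theta_5$ and $\Theta_6$. The half-period from a midpoint to $\eta_\mu$ then identifies $\eta_\mu$ with $\Theta_\mu$.

The factor vanishing at $q_1$ is therefore $\mathsf H_4$. It belongs to the smallest eigenvalue, which is $-y(u+u^2)$ because $u>\sqrt2-1$. Thus $\mathsf H_\pm>0$ on $[0,q_1]$, and $\varrho>0$.

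On this interval, the sum in (13) is a positive multiple of $(1+y)^2(\mathsf H_-/\mathsf H_+)^4-(1-y)^2$. For $y_c<y\le1$ it is positive, so the first zero of $T'$ is the simple zero $q_1$. For $y=y_c$ it is non-negative and has a zero. Its first zero is either interior, and hence multiple, or equal to $q_1$. In both cases $m\ge3$. ∎

At $u=1$ we have $\mathsf H_+=1+6yq$, $\mathsf H_-=1$ and $yq_1=1/6$. The same formula then gives $y_c=3/5$, which is dual to the critical value $y=4$ of the model of Section 7.2.
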